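\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,bm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{main}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\tg}{\tilde g}
\newcommand{\bg}{\mathring{\tilde g}}
\newcommand{\ga}{\tilde g_{\rm ap}}
\newcommand{\Ga}{\mathsf G_{\rm ap}}
\newcommand{\D}{\mathsf D}
\newcommand{\G}{\mathsf G}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\scri}{\mathscr I^+}
\newcommand{\dd}{\mathrm d}
\newcommand{\uchi}{\underline\chi}
\newcommand{\ueta}{\underline\eta}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{\textbf{Non-linear stability of the Cosmological region of the Kerr-de Sitter spacetime for non-decaying data on the horizons}}
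\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Cosmological region of the Schwarzschild-de Sitter and Kerr-de Sitter spacetimes is shown to be non-linearly stable for characteristic data prescribed on the whole of the two Cosmological horizons. The perturbation only has to be uniformly small: no decay rate is assumed, and the geometry of the horizons need not converge. The development is future geodesically complete, has a smooth conformal boundary and stays uniformly close to the background. If one horizon is close to a Kerr-de Sitter horizon at late times, the same conclusions hold near its asymptotic point, however large the data are elsewhere. The proof combines the red-shift effect for the transversal derivatives on the horizons with the extended conformal Einstein field equations.
\end{abstract}

\section{Introduction}

A black hole in a universe with positive Cosmological constant is surrounded by a Cosmological horizon. Beyond this horizon the spacetime expands towards a spacelike conformal boundary $\scri$. The stability problem for such a black hole thus has one part concerning the stationary region between the horizons, see \cite{HinVas18}, and another concerning the expanding, or \emph{Cosmological}, region. This article deals with the second.

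\medskip
Friedrich's conformal field equations \cite{Fri86,Fri91} turn the long-time behaviour of an expanding vacuum spacetime into a question of Cauchy stability on a finite interval. Minucci and Valiente Kroon \cite{MinVal23} used them to prove stability of the Schwarzschild-de Sitter spacetime in the domain of dependence of a finite spacelike cylinder $\{r=r_\star,\ |t|<t_\bullet\}$. The goal they set for their programme is a stability theorem for data on the Cosmological horizons. They expected that such data would have to be kept away from, or be unperturbed near, the \emph{asymptotic points} where the horizons meet $\scri$. We prove a theorem of this kind with neither restriction.

\medskip
\noindent\textbf{The Kerr-de Sitter spacetime.}
The background may be any member of the Kerr-de Sitter family whose Cosmological horizon is non-degenerate. This includes all sub-extremal black holes, with no smallness of the rotation. The Cosmological region is bounded to the past by two null hypersurfaces which meet in a sphere. Characteristic data on them consist of the metric and the torsion 1-form of their sections. Derivatives along a generator with affine parameter $V$ are taken with respect to $\log(1+V)$, which at late times is essentially a multiple of the Killing time.

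\medskip
\noindent\textbf{The main result.}
In informal terms, we prove the following.

\begin{main}
Consider smooth vacuum characteristic data with bounded derivatives of every order.
\begin{itemize}
\item[(i)] Suppose that the data are uniformly close, with finitely many derivatives, to the Kerr-de Sitter data on both Cosmological horizons. Then their development is future causally geodesically complete. It has a smooth spacelike conformal boundary $\mathbb R\times\Sph$ and is uniformly close to the background from the horizons up to this boundary.
\item[(ii)] Suppose only that the data on one horizon are close to the Kerr-de Sitter data at late times. Then the same conclusions hold in a neighbourhood of the corresponding asymptotic point, which includes a half-cylinder of $\scri$.
\item[(iii)] If the perturbation decays along a horizon, at any rate slower than $e^{-\nu\kappa t}$ for some $\nu<1$, where $\kappa$ is the surface gravity, then the solution approaches the background at the same rate, up to and including $\scri$.
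\end{itemize}
\end{main}

The precise statement is Theorem \ref{Thm:Main}. Parts (i) and (ii) do not require the horizons to settle down, and Section \ref{Sec:Examples} gives data for which they never do. In (ii) the data at early times, and those on the transversal null hypersurface, may be arbitrarily large.

\medskip
\noindent\textbf{Other approaches.}
The strongest earlier results on the Cosmological region known to us are those of Fournodavlos and Schlue \cite{FouSch24} and of Hintz and Vasy \cite{HinVas24}. The first proves stability for data on a complete spacelike cylinder. The second localises the result near an asymptotic point and shows that the conformal boundary is smooth; see \cite{Lei26} for the extension of its method to de Sitter space in all dimensions. In both, the data lie strictly inside the Cosmological region and tend to Kerr-de Sitter data along the cylinder: the difference is at least square integrable in \cite{FouSch24} and decays exponentially in \cite{HinVas24}. Here the data are placed on the horizons, and convergence is not assumed.

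For data on the horizons, Schlue has treated linear waves \cite{Sch15} and the decay of the Weyl curvature under assumptions on the metric \cite{Sch22}. Costa, Nat\'ario and Oliveira \cite{CosNatOli19} have treated the spherically symmetric Einstein-Maxwell-scalar field system, assuming convergence with no rate. Part (ii) is a vacuum counterpart of their theorem without symmetry. Inside a black hole with vanishing Cosmological constant, Luk and Sbierski \cite{LukSbi26} evolve data on an event horizon which approach Kerr at a prescribed rate.

Several ingredients of the proof are known in other settings. The damping of transversal derivatives on a non-degenerate horizon is the red-shift effect \cite{DafRod09}. Summing a formal solution and then correcting it is the basis of Rendall's treatment of the characteristic problem \cite{Ren90}. Removing an error of infinite order by evolving from slices that approach the boundary was used by Petersen on compact Cauchy horizons \cite{Pet18}, and a related construction at $\scri$ is in \cite{Hin24}. The last step, from a cylinder to $\scri$, is Friedrich's argument in a variant of the gauge of \cite{Fri95,MinVal23}. What is added here is that, for the non-linear equations, all of this can be done uniformly along an infinite dynamical horizon, because the Raychaudhuri equation by itself supplies the only decay that is needed.

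\subsection*{Outline of the article}
Section \ref{Sec:Tools} collects the field equations and a standard energy estimate. Section \ref{Sec:Background} describes the background and the class of data. Section \ref{Sec:Approx} constructs an approximate solution near the horizons, and Section \ref{Sec:Near} corrects it to an exact solution which reaches a spacelike cylinder. Section \ref{Sec:Far} continues from the cylinder to $\scri$. The main theorem and examples are in Section \ref{Sec:Main}, and Section \ref{Sec:Conclusions} discusses what remains open.

\subsection*{Notations and conventions}
The signature is $(-,+,+,+)$. Physical objects carry a tilde and background objects a ring. The letters $a,b,\dots$ are abstract spacetime indices, $A,B,\dots$ are indices on $\Sph$, and $\alpha,\beta$ are coordinate indices. Boldface letters are frame indices, with $\bm i=1,2,3$. The round metric is $\sigma$. A metric is called \emph{vacuum} if
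\begin{equation}
\mathcal E(\tg)\equiv \mathrm{Ric}(\tg)-\lambda\tg=0,
\label{EFE}
\end{equation}
and we scale so that $\lambda=3$. A \emph{future development} of characteristic data is a vacuum spacetime which induces the data on its past boundary and in which every past inextendible causal curve reaches that boundary.

\section{Tools of null and conformal geometry}
\label{Sec:Tools}

\subsection{The characteristic initial value problem}

Let $Q\equiv[0,\infty)_U\times[0,\infty)_V\times\Sph$ and
\[
\C_+\equiv\{U=0\},\qquad \C_-\equiv\{V=0\},\qquad \C\equiv\C_+\cup\C_-,\qquad \mathcal B\equiv\C_+\cap\C_-.
\]
A metric is in \emph{double null form} if
\begin{equation}
\tg=-2e^{2\omega}\dd U\dd V+\gamma_{AB}(\dd\theta^A-b^A\dd V)(\dd\theta^B-b^B\dd V),
\qquad \omega|_\C=0,\quad b|_{\C_+}=0.
\label{DoubleNull}
\end{equation}
The condition on $\omega$ makes $V$ and $U$ affine parameters on $\C_+$ and $\C_-$. We write $\G\equiv(\omega,\gamma,b)$. Let $D$, $\dd$ and $\mathcal K$ be the connection, exterior derivative and Gauss curvature of the spheres $(\Sph,\gamma)$, and let $\zeta$ be their torsion 1-form. Set
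\[
\ell\equiv\partial_V+b,\qquad 2\chi\equiv\partial_V\gamma+\mathcal L_b\gamma,\qquad 2\uchi\equiv\partial_U\gamma,\qquad \eta\equiv\dd\omega+\zeta,\qquad\ueta\equiv\dd\omega-\zeta.
\]
A vacuum metric satisfies the null structure equations
\begin{subequations}
\label{Structure}
\begin{align}
\partial_Ub&=2e^{2\omega}\zeta^\sharp,\label{Sb}\\
\partial_U\chi_{AB}&=2\chi_{C(A}\uchi_{B)}{}^C-\tfrac12(\tr\chi\,\uchi+\tr\uchi\,\chi)_{AB}\nonumber\\
&\qquad+e^{2\omega}\big(D_{(A}\eta_{B)}+\eta_A\eta_B+\tfrac12(\lambda-\mathcal K)\gamma_{AB}\big),\label{Schi}\\
\partial_U(\ell\omega)&=\tfrac12(\tr\chi\tr\uchi-\chi\cdot\uchi)+\tfrac12e^{2\omega}\big(\mathcal K+2\eta\cdot\ueta-|\ueta|^2\big),\label{Somega}\\
\partial_U\ueta&=\dv\uchi-\dd\tr\uchi+\tr\uchi\,\eta,\label{Sueta}\\
(\partial_V+\mathcal L_b)\eta&=\dv\chi-\dd\tr\chi+\tr\chi\,\ueta.\label{Seta}
\end{align}
\end{subequations}
These are the equations of \cite[Chapter 1]{Chr09} with the Cosmological constant included and the curvature eliminated through the Gauss and Codazzi equations.

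A \emph{data set} $\D=(\gamma,\zeta)$ consists of smooth families of metrics and 1-forms on the sections of $\C_+$ and of $\C_-$, which agree on $\mathcal B$ and satisfy the constraints. On $\C_+$ these are
\begin{equation}
\partial_V\tr\chi=-|\chi|^2,\qquad \partial_V\zeta+\tr\chi\,\zeta=\dv\chi-\dd\tr\chi,
\label{Constraints}
\end{equation}
and on $\C_-$ they are obtained by replacing $(V,\chi,\zeta)$ with $(U,\uchi,-\zeta)$. We use the following local result. It is due to Rendall \cite{Ren90} near $\mathcal B$, and to Luk \cite{Luk12} and Cabet, Chru\'sciel and Tagne Wafo \cite{CabChrTag16} along the hypersurfaces. For its statement with a Cosmological constant see \cite[Theorem 3 and Remark 1]{MarPaeSen19}.

\begin{lemma}
\label{Lem:Local}
Given a data set, every compact portion $\C\cap\{U\le U_1,\,V\le V_1\}$ of its domain has a neighbourhood in $Q$ carrying a smooth vacuum metric of the form \eqref{DoubleNull} which induces the data.
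\end{lemma}

The lemma gives no control on the neighbourhood as $U_1,V_1\to\infty$. We only use the Taylor series of this metric along $\C$.

\subsection{The extended conformal Einstein field equations}

Let $\tg$ be vacuum, let $g=\Theta^2\tg$, and let $\{e_{\bm a}\}$ be a $g$-orthonormal frame, so that $g_{\bm{ab}}=\mathrm{diag}(-1,1,1,1)$. A covector $\beta$ defines a Weyl connection by
\[
\hat\nabla_av^b=\tilde\nabla_av^b+S_{ac}{}^{bd}\beta_dv^c,\qquad
S_{ac}{}^{bd}\equiv\delta_a{}^b\delta_c{}^d+\delta_a{}^d\delta_c{}^b-g_{ac}g^{bd}.
\]
Its coefficients are given by $\hat\nabla_{e_{\bm a}}e_{\bm b}=\hat\Gamma_{\bm a}{}^{\bm c}{}_{\bm b}e_{\bm c}$, and its Schouten tensor is
\begin{equation}
\hat L_{ab}=\tfrac16\lambda\tg_{ab}-\hat\nabla_a\beta_b-\tfrac12S_{ab}{}^{cd}\beta_c\beta_d.
\label{Schouten}
\end{equation}
Put $d_a\equiv\Theta\beta_a$, $f_{\bm a}\equiv\frac14\hat\Gamma_{\bm a}{}^{\bm b}{}_{\bm b}$, and let $d^a{}_{bcd}\equiv\Theta^{-1}C^a{}_{bcd}$ be the rescaled Weyl tensor. These fields satisfy the equations \cite{Fri95}, \cite[Chapter 8]{Val16}
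\begin{equation}
\begin{gathered}
[e_{\bm a},e_{\bm b}]=(\hat\Gamma_{\bm a}{}^{\bm c}{}_{\bm b}-\hat\Gamma_{\bm b}{}^{\bm c}{}_{\bm a})e_{\bm c},\qquad
\hat R^c{}_{dab}=\Theta d^c{}_{dab}+2S_{d[a}{}^{ce}\hat L_{b]e},\\
\hat\nabla_c\hat L_{db}-\hat\nabla_d\hat L_{cb}=d_ad^a{}_{bcd},\qquad
\hat\nabla_ad^a{}_{bcd}=f_ad^a{}_{bcd},
\end{gathered}
\label{XCFE}
\end{equation}
which contain no negative powers of $\Theta$.

\subsection{Hyperbolic systems with uniform coefficients}

Consider $I\times\mathbb R\times\Sph$ with a time coordinate $T\in I$. A \emph{uniform family of charts} assigns to each point $p$ coordinates $(T-T(p),x)$ centred at $p$, defined for $|x|<2$, $|T-T(p)|<1$ and $T\in I$, whose transition maps have uniformly bounded derivatives of each order. Let $\mu>0$ be a function with $\log\mu$ uniformly Lipschitz in these charts. For a tensor field $w$ put
\[
E_{k,\mu}[w](T)\equiv\sup_{T(p)=T}\mu(p)\,\|w(T,\cdot)\|_{H^k(|x|<1)},\qquad E_k\equiv E_{k,1}.
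\]
We consider systems which in every chart have one of the forms
\[
A^\alpha(\cdot,w)\partial_\alpha w+B(\cdot,w)=F,\qquad
G^{\alpha\beta}(\cdot,w)\partial_\alpha\partial_\beta w+B(\cdot,w,\partial w)=F.
\]
Here the $A^\alpha$ are symmetric, $G^{\alpha\beta}$ is Lorentzian, and $B$ vanishes when its arguments $w$, $\partial w$ do. In the second case $E_{k,\mu}[w]$ denotes the norm of the pair $(w,\partial w)$.

\begin{lemma}
\label{Lem:Energy}
Suppose that for $E_3[w]\le c$ the system is uniformly hyperbolic with respect to $T$, and that its coefficients and $F$ have uniformly bounded derivatives of each order. Then data at $T=T_1$, with $E_3<c$ and all $E_k$ finite, determine a unique smooth solution. It persists for as long as $E_3[w]\le c'$ for some $c'<c$, and for $k\ge3$
\begin{equation}
E_{k,\mu}[w](T)\le C_ke^{C_k(T-T_1)}E_{k,\mu}[w](T_1)+C_k\int_{T_1}^Te^{C_k(T-T')}E_{k,\mu}[F](T')\,\dd T'.
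\label{Energy}
\end{equation}
The constant $C_k$ depends on $k$, $c$, the constants of hyperbolicity, the Lipschitz constant of $\log\mu$ and bounds on finitely many derivatives of the coefficients and of $F$. It does not depend on $T_1$.
\end{lemma}

\begin{proof}
The second form reduces to the first. Existence, uniqueness and continuation follow from the local theory of symmetric hyperbolic systems \cite{Kat75}, \cite[Chapter 16]{Tay11}, applied in each chart, and from finite speed of propagation.

There is a fixed $h>0$ such that the past domain of dependence of $\{|x|<1\}$ over a time $h$ lies in a truncated cone with base in $\{|x|<3/2\}$. Since $E_3$ controls the $C^1$ norm and $B$ vanishes at $w=0$, Moser's inequalities make the $H^k$ energy estimate on this cone linear in the $H^k$ norms of $w$ and $F$. The base is covered by a bounded number of unit balls, on which the values of $\mu$ are comparable. This gives \eqref{Energy} for $T-T_1\le h$, and iteration gives it in general.
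\end{proof}

Pointwise bounds, including bounds on time derivatives, follow from \eqref{Energy} by Sobolev's inequality and the equation. We use this without further comment.

\section{The Kerr-de Sitter spacetime}
\label{Sec:Background}

\subsection{Basic properties}

The background metric is
\begin{multline*}
\bg=\rho^2\Big(\frac{\dd r^2}{\Delta}+\frac{\dd\vartheta^2}{\Delta_\vartheta}\Big)
+\frac{\Delta_\vartheta\sin^2\vartheta}{\rho^2}\Big(\frac{a\,\dd t-(r^2+a^2)\dd\varphi}{1+a^2}\Big)^2
-\frac{\Delta}{\rho^2}\Big(\frac{\dd t-a\sin^2\vartheta\,\dd\varphi}{1+a^2}\Big)^2,
\end{multline*}
where
\[
\Delta\equiv(r^2+a^2)(1-r^2)-2mr,\qquad \Delta_\vartheta\equiv1+a^2\cos^2\vartheta,\qquad\rho^2\equiv r^2+a^2\cos^2\vartheta.
\]
For $a=0$ this is the Schwarzschild-de Sitter metric. \emph{We assume that the largest real root $r_c$ of $\Delta$ is positive and simple.} In the Kruskal extension \cite{GibHaw77,Bor18} the Cosmological region $r>r_c$ is then bounded to the past by a bifurcate Killing horizon of
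\[
\xi\equiv\partial_t+\frac{a}{r_c^2+a^2}\partial_\varphi,
\]
with surface gravity $\kappa>0$. We denote by $\M$ the Cosmological region together with this horizon.

\subsection{Coordinates near the horizons}

Identify the horizon with $\C$ by means of affine parameters with $\bg(\partial_U,\partial_V)=-1$ on the bifurcation sphere $\mathcal B$, and construct coordinates \eqref{DoubleNull} near $\mathcal B$. The flow of $\xi$ fixes $\mathcal B$ and rescales its null normals. Hence, with a suitable labelling of the horizons, it acts by the \emph{boosts}
\[
(U,V,\theta)\mapsto(e^{-\kappa s}U,e^{\kappa s}V,\theta).
\]
Using this flow, the coordinates extend to $Q_{\delta_0}$ for some $0<\delta_0<1$, where $Q_\delta\equiv Q\cap\{UV\le\delta\}$. The background data $\mathring\D=(\mathring\gamma,\mathring\zeta)$ are constant along the generators. We fix $r_c<r_\star<r_\star'$ with $\{r\le r'_\star\}\subset Q_{\delta_0/2}$ and write $\mathcal S_\star\equiv\{r=r_\star\}$.

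On $Q_{\delta_0}$ define
\[
y\equiv\log\frac{1+V}{1+U}.
\]
The asymptotic points correspond to $y\to\pm\infty$. The \emph{boosted chart} at $p$ is $(U',V',\theta)\equiv(e^{y(p)}U,e^{-y(p)}V,\theta)$. At the point $p$ itself one has
\begin{equation}
U'V'=UV,\qquad UV\le U'\le1,\qquad UV\le V'\le1.
\label{Boosted}
\end{equation}
The form \eqref{DoubleNull} and the equations \eqref{Structure} are the same in all boosted charts, with $b'=e^{y(p)}b$. So are the components of $\bg$.

\subsection{The conformal extension}

For $r\ge r_\star$ let $z\equiv1/r$, $\tau\equiv z_\star-z$ with $z_\star\equiv1/r_\star$, and $\Theta\equiv z^2\sqrt{-\Delta}/\rho$. The quotient $\Theta/z$ is smooth and positive up to $z=0$, and
\[
\mathring g\equiv\Theta^2\bg=-\dd\tau^2+\mathring h(\tau).
\]
Here $\mathring h(\tau)$ is a smooth family of $t$-independent Riemannian metrics on $\mathbb R\times\Sph$ for $0\le\tau\le z_\star$. Attaching $\scri\equiv\{z=0\}$ to $\M$ gives $\overline\M$. We extend $\Theta$ to $\M$ as a positive $\xi$-invariant function.

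The manifold $\mathbb R\times\Sph\simeq\mathbb R^3\setminus\{0\}$ has the global frame $|x|\partial_{x^i}$, $|x|=e^t$, which is invariant under translations of $t$. Orthonormalising it gives a $t$-invariant frame $\{\mathring e_{\bm a}\}$ with $\mathring e_{\bm0}=\partial_\tau$. Take $\beta=\dd\log\Theta$, so that the Weyl connection is the Levi-Civita connection of $\mathring g$. The Weyl tensor vanishes on $\scri$. Hence all the fields in \eqref{XCFE} are smooth up to $\scri$, and they are independent of $t$.

\subsection{Norms and admissible data}

For a tensor field $q$, let $|q|_k(p)$ be the size at $p$ of its derivatives of order at most $k$. On $Q_{\delta_0}$ these are computed in the boosted chart at $p$, and on $\{r\ge r_\star\}$ with the metric $\dd\tau^2+\dd t^2+\sigma$. For fields on $\C$ only tangential derivatives are counted. On the overlap of the two regions the definitions are equivalent and $y-\kappa t$ is bounded, because the overlap is compact modulo the flow of $\xi$. We extend $y$ to $\overline\M$ so that $y-\kappa t$ and its derivatives are bounded for $r\ge r_\star$.

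A \emph{weight} is a function $\mu=\mu(y)\ge1$ such that $\log\mu$ has Lipschitz constant $\nu<1$. Set
\[
\|q\|_k\equiv\sup|q|_k,\qquad [q]_k\equiv\limsup_{y\to+\infty}|q|_k,\qquad\|q\|_{k,\mu}\equiv\sup\mu|q|_k.
\]

A data set is \emph{two-sided} if it is given on all of $\C$. It is \emph{one-sided} if it is given on $\C_+$ and on a neighbourhood in $\C_-$ of $\{U\le U_0\}$ for some $U_0>0$; norms are then taken over $U\le U_0$. It is \emph{admissible} if $\|\D\|_k<\infty$ for all $k$ and $\gamma\ge c\sigma$ for some $c>0$. We consider the following hypotheses on admissible data:
\begin{itemize}
\item[(H1)] $\D$ is two-sided and $\|\D-\mathring\D\|_n\le\eps$;
\item[(H2)] $\D$ is one-sided and $[\D-\mathring\D]_n\le\eps$;
\item[(H3)] $\|\D-\mathring\D\|_{k,\mu}<\infty$ for all $k$, for a given weight $\mu$.
\end{itemize}
A constant is \emph{universal} if it depends only on the background and on the number of derivatives being estimated. In every bound of the form $C\eps$ below, $C$ is universal, and it is understood that $n$ exceeds, and $\eps>0$ is below, a universal constant.

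\section{Construction of an approximate solution}
\label{Sec:Approx}

\subsection{The transversal derivatives on the horizons}

Let $\G_j$ be the $j$-th transversal derivative on $\C$ of the solution of Lemma \ref{Lem:Local}, measured in the boosted charts:
\[
\G_j\equiv(\omega_j,\gamma_j,b_j)\equiv
\begin{cases}
e^{-jy}(\partial_U^j\omega,\partial_U^j\gamma,e^y\partial_U^jb)&\text{on }\C_+,\\
e^{jy}(\partial_V^j\omega,\partial_V^j\gamma,e^y\partial_V^jb)&\text{on }\C_-.
\end{cases}
\]
Define $\zeta_j$ in the same way as $\gamma_j$. The proof below shows that these quantities are determined by the data.

\begin{proposition}
\label{Prop:Jets}
For admissible data, $\|\G_j\|_k<\infty$ for all $j$ and $k$. Moreover
\[
\|\G_j-\mathring\G_j\|_k\le C\eps,\qquad[\G_j-\mathring\G_j]_k\le C\eps,\qquad\|\G_j-\mathring\G_j\|_{k,\mu}<\infty
\]
hold under {\rm(H1)}, {\rm(H2)} and {\rm(H3)}, respectively.
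\end{proposition}

\begin{proof}
\emph{Step 1: the flux is finite.} On $\C_+$ put $v\equiv y=\log(1+V)$ and $X\equiv e^v\chi=\frac12\partial_v\gamma$. The first equation in \eqref{Constraints} reads $\partial_v\tr X=\tr X-|X|^2$. Since $\tr X=\partial_v\log\sqrt{\det\gamma}$, on each generator
\begin{equation}
\int_{v_1}^{v_2}|X|^2\,\dd v=\Big(\log\sqrt{\det\gamma}-\tr X\Big)\Big|_{v_1}^{v_2}.
\label{Flux}
\end{equation}
The right-hand side is bounded for admissible data. It is at most $C\eps$ under (H1), and also under (H2) when $v_1$ is large.

\smallskip
\emph{Step 2: a damped equation.} Suppose that a tensor $Z$ on the sections satisfies
\begin{equation}
\partial_vZ+jZ=X*Z+P,\qquad j\ge1,
\label{Damped}
\end{equation}
where $X*Z$ is a contraction with bounded coefficients. Fix $\nu'<1$, with $\nu'>\nu$ if (H3) is assumed. By \eqref{Flux} and the Cauchy-Schwarz inequality, $\int_{v'}^v|X|\le C(v-v')^{1/2}$. Any fixed multiple of this is at most $(1-\nu')(v-v')+C'$. Gr\"onwall's inequality therefore gives
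\begin{equation}
|Z(v)|\le Ce^{-\nu'(v-v_1)}|Z(v_1)|+C\int_{v_1}^ve^{-\nu'(v-v')}|P(v')|\,\dd v'.
\label{Gronwall}
\end{equation}
Angular derivatives of $Z$ satisfy equations of the same form, with lower angular derivatives of $Z$ added to the source. Derivatives in $v$ are read off from the equation. Thus all $\|Z\|_k$ are finite if all $\|P\|_k$ are.

If $\mathring Z$ solves the background equation, in which $X=0$, then $Z-\mathring Z$ solves \eqref{Damped} with source $X*\mathring Z+P-\mathring P$. Here $X$ is a derivative of $\frac12(\gamma-\mathring\gamma)$. Hence each of the three bounds in the statement passes from $P-\mathring P$ to $Z-\mathring Z$:
\begin{itemize}
\item Under (H1) take $v_1=0$. The initial values below are derivatives of the data at $\mathcal B$, so their perturbation is at most $C\eps$.
\item Under (H2) take $v_1$ large, so that the constants in \eqref{Gronwall} are universal. The first term then disappears as $v\to\infty$.
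\item Under (H3) take $v_1=0$ and use $\mu(v)\le e^{\nu(v-v')}\mu(v')$.
\end{itemize}
The same holds on $\C_-$, with $u\equiv\log(1+U)$ and $e^u\uchi$ in place of $v$ and $X$.

\smallskip
\emph{Step 3: the hierarchy on $\C_+$.} The quantities $\G_0$ and $\zeta_0$ are given. Suppose that the bounds hold for $\G_i$ and $\zeta_i$ with $i<j$. Call an expression \emph{known} if it is a smooth function of finitely many tangential derivatives of quantities already treated. By the mean value theorem, a known expression satisfies the bounds too.

Apply $\partial_U^{j-1}$ to \eqref{Sb}--\eqref{Sueta} and restrict to $\C_+$, where $b=0$. By boost covariance all the terms in an equation carry the same power of $e^v$, which we divide out. Note that
\[
\partial_V\partial_U^j\gamma=e^{(j-1)v}(\partial_v\gamma_j+j\gamma_j),
\]
and likewise for $\omega$. We obtain, in this order:
\begin{itemize}
\item From \eqref{Sb}, $b_j$ is known.
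\item From \eqref{Schi}, $\gamma_j$ satisfies \eqref{Damped} with known $P$. Indeed, $\partial_U^j(\mathcal L_b\gamma)$ contains only $b_1,\dots,b_j$ and $\gamma_0,\dots,\gamma_{j-1}$. On the right-hand side, $\gamma_j$ occurs only when all derivatives fall on $\uchi$, and it is then multiplied by $\chi$. The initial value of $\gamma_j$ on $\mathcal B$ is given by the data on $\C_-$.
\item From \eqref{Somega}, $\partial_v\omega_j+j\omega_j$ is known, and $\omega_j=0$ on $\mathcal B$.
\item From \eqref{Sueta}, $\zeta_j-\dd\omega_j$ is known.
\end{itemize}
Step 2 closes the induction.

\smallskip
\emph{Step 4: the hierarchy on $\C_-$.} For one-sided data this portion is compact, and the bounds required there are immediate. In general, \eqref{Sb} gives $\partial_ub_0+b_0=2\zeta^\sharp$ with $b_0=0$ on $\mathcal B$, which settles $j=0$. For $j\ge1$ we obtain, in this order:
\begin{itemize}
\item Applying $\partial_V^{j-1}$ to \eqref{Schi}, the tensor $e^{-ju}\partial_V^{j-1}\chi$ satisfies the analogue of \eqref{Damped} with known source. Its initial value is given by the data on $\C_+$. Then $\gamma_j$ follows from $\partial_V\gamma=2\chi-\mathcal L_b\gamma$.
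\item Applying $\partial_V^{j-1}$ to \eqref{Somega}, the function $Z=e^{-ju}\partial_V^{j-1}(\ell\omega)$ has $\partial_uZ+jZ$ known and vanishes on $\mathcal B$. Then $\omega_j$ follows from $\partial_V\omega=\ell\omega-b(\omega)$.
\item Applying $\partial_V^{j-1}$ to \eqref{Seta}, $\zeta_j+\dd\omega_j$ is known.
\item Applying $\partial_V^j$ to \eqref{Sb}, $\partial_ub_j+(j+1)b_j$ is known, and $b_j=0$ on $\mathcal B$.
\end{itemize}
Step 2 again closes the induction.
\end{proof}

\begin{remark}
Identity \eqref{Flux} is the only decay used in this article. It is a consequence of the constraints, and it does not make $\gamma$ converge.
\end{remark}

\subsection{Summation of the Taylor series}

Define $T$ by $UV=e^{2T}$. A field is \emph{rapidly decreasing} if, for all $k$ and $N$, it satisfies $|\cdot|_k\le C_{k,N}e^{NT}$. For one-sided data fix cut-off functions $\psi_1(U)$ and $\psi_2(U)$ with values in $[0,1]$. The first equals $1$ for $U\le U_0/2$ and $0$ for $U\ge U_0$. The second equals $1$ for $U\le U_0/4$ and $0$ for $U\ge U_0/2$. For two-sided data put $\psi_1=\psi_2=1$.

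\begin{proposition}
\label{Prop:Approx}
Given admissible data and $k_1\in\mathbb N$, there is a smooth $\Ga$ on $Q_{\delta_0}$, with all $\|\Ga\|_k$ finite, which has the following properties.
\begin{itemize}
\item[(i)] It has the Taylor series of $\G$ along $\C\cap\{\psi_1=1\}$. On some $Q_\delta$ it defines a metric $\ga$ of the form \eqref{DoubleNull} with $\gamma_{\rm ap}$ uniformly positive, and $F\equiv\psi_2\,\mathcal E(\ga)$ is rapidly decreasing.
\item[(ii)] Under {\rm(H1)}, $\ga$ is a metric on all of $Q_{\delta_0}$, and there
\begin{equation}
|\Ga-\mathring\G|_{k_1}\le C\eps,\qquad |F|_k\le C\eps e^{NT}\quad\text{for }k+N+2\le k_1.
\label{SmallError}
\end{equation}
Under {\rm(H2)} the same holds on $Q_{\delta_0}\cap\{y\ge y_1\}$ for some $y_1$.
\item[(iii)] Under {\rm(H3)} all $\|\Ga-\mathring\G\|_{k,\mu}$ are finite and $\mu|F|_k\le C_{k,N}e^{NT}$ for all $k$ and $N$, on the regions in {\rm(i)} and {\rm(ii)}.
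\end{itemize}
\end{proposition}

\begin{proof}
Take $\mu=1$ if (H3) is not assumed, and $\eps=1$ if neither (H1) nor (H2) is. Let $\psi$ be a cut-off function equal to $1$ near $0$ and vanishing on $[1,\infty)$. With $s\equiv U(1+V)$, put
\[
H_+\equiv\sum_{j\ge0}\psi(s/\epsilon_j)\,\frac{U^j}{j!}\,\partial_U^j(\G-\mathring\G)\big|_{\C_+}.
\]
In the boosted charts the $j$-th term is $\psi(s/\epsilon_j)s^j(\G_j-\mathring\G_j)/j!$ up to bounded smooth factors, and $s$ has bounded derivatives on its support. So for $j\ge1$ its $\|\cdot\|_{j-1,\mu}$ norm is $O(\epsilon_j)$. Choose $\epsilon_j=1$ for $j\le2k_1$. For $j>2k_1$ choose $\epsilon_j\le1$ so that this norm is at most $2^{-j}\eps$. Then $H_+$ is smooth, all its weighted norms are finite, and it satisfies the bounds of Proposition \ref{Prop:Jets} up to order $2k_1$.

Define $H_-$ in the same way, with $U$ and $V$ exchanged and $k_1$ in place of $2k_1$, from the Taylor coefficients of $\G-\mathring\G-H_+$ on $\C_-$. These coefficients vanish to infinite order at $\mathcal B$, so $H_-$ vanishes to infinite order on $\C_+$. Also, $H_-$ vanishes for $V\ge1$. The field
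\[
\Ga\equiv\mathring\G+\psi_1(H_++H_-)
\]
then has the required Taylor series and bounds.

By \eqref{Boosted}, a point $p$ is joined to $\C$ by a coordinate segment of length $\min(U',V')\le e^T$ in its boosted chart. Along this segment $y$ changes by at most $\log2$. On $\C$ the tensor $\gamma_{\rm ap}$ is a convex combination of $\gamma$ and $\mathring\gamma$, so it is uniformly positive on $Q_\delta$ for small $\delta$. By Lemma \ref{Lem:Local}, $F$ vanishes to infinite order on $\C$. Taylor's theorem along the segment gives
\[
|F|_k(p)\le C_{k,N}\,e^{NT}\sup_{\text{segment}}|F|_{k+N}.
\]
Finally, $\mathcal E(\ga)=\mathcal E(\ga)-\mathcal E(\bg)$, and $\mathcal E$ is the same smooth function of the 2-jet of $\G$ in every boosted chart. Hence $|\mathcal E(\ga)|_k\le C|\Ga-\mathring\G|_{k+2}$, with $C$ depending on the bounds for $\Ga$. Since $\psi_2=1$ for large $y$, this proves all the claims about $F$.
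\end{proof}

\section{From the horizons to a spacelike cylinder}
\label{Sec:Near}

\subsection{A uniform description of the region near the horizons}

In the interior of $Q$ write $U=e^{T-Y}$ and $V=e^{T+Y}$. By \eqref{Boosted}, $|Y-y|\le|T|$. Both horizons now lie at $T=-\infty$, and, omitting the subscript on $\Ga$,
\begin{equation}
\begin{split}
e^{-2T}\ga={}&2e^{2\omega}(-\dd T^2+\dd Y^2)\\
&+e^{-2T}\gamma_{AB}\big(\dd\theta^A-Vb^A(\dd T+\dd Y)\big)\big(\dd\theta^B-Vb^B(\dd T+\dd Y)\big).
\end{split}
\label{Milne}
\end{equation}
At a point $p$ use the \emph{rescaled chart} $(T-T(p),\,Y-Y(p),\,e^{-T(p)}\theta)$, where $\theta$ are normal coordinates on $\Sph$ centred at $p$. For $T\le T_0\equiv\frac12\log\delta_0$ these charts form a uniform family, in which $y$ is uniformly Lipschitz.

One has $\partial_T=V'\partial_{V'}+U'\partial_{U'}$ and $\partial_Y=V'\partial_{V'}-U'\partial_{U'}$. Moreover $Vb=V'b'$, and $b'/U'$ has bounded derivatives because $b=0$ on $\C_+$. Thus $Vb$ and all its derivatives in the rescaled charts are $O(e^{2T})$. It follows that \eqref{Milne} has uniformly bounded derivatives in the rescaled charts and is uniformly hyperbolic with respect to $T$.

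By \eqref{Boosted}, passing between boosted and rescaled charts changes the size of $k$ derivatives of a tensor by at most a factor $Ce^{c_k|T|}$, with $c_k$ universal. In particular, rapid decrease means the same in both. A rapidly decreasing field extends smoothly to $\C$, where it vanishes to infinite order.

\subsection{Correction of the approximate solution}

\begin{proposition}
\label{Prop:Near}
For admissible data there are $\delta>0$ and a rapidly decreasing tensor $w$ on $Q_\delta$ such that $\tg\equiv\ga+w$ is vacuum on $Q_\delta$ if the data are two-sided, and on $Q_\delta\cap\{U\le U_0/8\}$ if they are one-sided. This metric induces the data. Given $k$, for a suitable choice of $k_1$:
\begin{itemize}
\item[(i)] Under {\rm(H1)} one can take $\delta=\delta_0$, and $\|\tg-\bg\|_k\le C\eps$.
\item[(ii)] Under {\rm(H2)} the solution extends to $Q_{\delta_0}\cap\{y\ge y_2\}$ for some $y_2$, and $[\tg-\bg]_k\le C\eps$.
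\end{itemize}
On these regions all $\|\tg-\bg\|_j$ are finite, and under {\rm(H3)} so are all $\|\tg-\bg\|_{j,\mu}$.
\end{proposition}

\begin{proof}
\emph{Step 1: the reduced equation.} Let
\[
\Upsilon_a\equiv\tg_{ab}\tg^{cd}\big(\Gamma[\tg]-\Gamma[\ga]\big)^b{}_{cd},
\]
and consider
\begin{equation}
\mathcal E(\tg)_{ab}-\tilde\nabla_{(a}\Upsilon_{b)}-\mathcal E(\ga)_{ab}=-F_{ab}.
\label{Reduced}
\end{equation}
The left-hand side is a quasilinear wave operator in $w$ which vanishes at $w=0$. The Ricci tensor and $\Upsilon_a$ are unchanged by constant rescalings of the metrics. So, in the rescaled chart at $p$, this operator is the reduced Einstein operator of $e^{-2T(p)}\tg$ with Cosmological constant $e^{2T(p)}\lambda$. Lemma \ref{Lem:Energy} therefore applies to $\hat w\equiv e^{-2T}w$.

For $i\in\mathbb N$ large, solve \eqref{Reduced} with zero Cauchy data at $T=-i$. As long as $E_3[\hat w]<c$, estimate \eqref{Energy} and the rapid decrease of $F$ give
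\begin{equation}
E_j[\hat w](T)\le C_j\int_{-\infty}^Te^{C_j(T-T')}E_j[F](T')\,\dd T'\le C_{j,N}e^{NT}
\label{Rapid}
\end{equation}
for all $j\ge3$ and $N>C_j$, with constants independent of $i$. Choose $\delta$ so that for $j=3$ the right-hand side is below $c/2$ when $e^{2T}\le\delta$. All these solutions then exist up to $e^{2T}=\delta$. By the Arzel\`a-Ascoli theorem a subsequence converges locally smoothly to a solution of \eqref{Reduced} which satisfies \eqref{Rapid}. So $w$ is rapidly decreasing, and $\tg$ has the Taylor series of $\ga$ on $\C$. In particular it induces the data. Under (H3) the same estimate holds with $E_{j,\mu}$.

\smallskip
\emph{Step 2: causal curves.} Parametrise a causal curve of $\tg$ by $T$. Its velocity is bounded in the rescaled charts. By \eqref{Milne}, the derivatives of $\log U$ and $\log V$ along it have sum $2$ and product at least $-C|\hat w|$. Hence
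\begin{equation}
\frac{\dd\log U}{\dd T}\ge-C|\hat w|,\qquad\frac{\dd\log V}{\dd T}\ge-C|\hat w|,\qquad\Big|\frac{\dd\theta}{\dd T}\Big|\le Ce^T.
\label{Causal}
\end{equation}
After decreasing $\delta$, we may assume that $|\dd Y/\dd T|\le2$ and that towards the past $U$ and $V$ grow by at most a factor $2$. It also follows from \eqref{Causal} that $U$, $V$ and $\theta$ converge as $T\to-\infty$. So every past inextendible causal curve ends on $\C$.

\smallskip
\emph{Step 3: the gauge condition.} Where $\psi_2=1$, equation \eqref{Reduced} reads $\mathcal E(\tg)_{ab}=\tilde\nabla_{(a}\Upsilon_{b)}$. The contracted Bianchi identity then gives
\[
\tilde\nabla^b\tilde\nabla_b\Upsilon_a+\tilde R_a{}^b\Upsilon_b=0.
\]
Multiplied by $e^{2T}$, this is a linear system to which Lemma \ref{Lem:Energy} applies. Let $p$ be a point of the region in the statement. By Step 2, $\psi_2=1$ on its causal past. So $\Upsilon(p)$ is the value at $p$ of the solution of this homogeneous system with the Cauchy data of $\Upsilon$ at any earlier time $T_1$. Therefore
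\[
|\Upsilon(p)|\le C_3'e^{C_3'(T(p)-T_1)}E_3[\Upsilon](T_1).
\]
Since $\Upsilon$ is rapidly decreasing, letting $T_1\to-\infty$ gives $\Upsilon(p)=0$. Hence $\tg$ is vacuum.

\smallskip
\emph{Step 4: hypothesis {\rm(H1)}.} Put $k'\equiv k+3$. The constants $c$, $C_3$ and $C_{k'}$ of Lemma \ref{Lem:Energy} involve only a fixed number of derivatives of $\Ga$. By \eqref{SmallError} they are universal once $k_1$ exceeds that number. Fix $N$ larger than $C_3$, $C_{k'}$ and $c_k$. Then increase $k_1$, which does not affect these constants, so that \eqref{SmallError} gives $E_{k'}[F](T)\le C\eps e^{NT}$, and likewise for time derivatives of $F$. Now \eqref{Rapid} reads
\begin{equation}
E_{k'}[\hat w](T)\le C\eps e^{NT}.
\label{Smallw}
\end{equation}
For small $\eps$ the solution therefore exists, and Steps 2 and 3 apply, up to $T=T_0$. Returning to the boosted charts gives $\|w\|_k\le C\eps$, which proves (i).

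\smallskip
\emph{Step 5: hypothesis {\rm(H2)}.} Keep $k'$, $N$ and $k_1$ as in Step 4. The tensor $w$ of Step 1 is rapidly decreasing. So there is $T_1<\frac12\log\delta$ such that $|w|_k\le\eps$ and $E_{k'}[\hat w](T)\le\eps e^{NT}$ for all $T\le T_1$.

Choose $Y_1$ so large that, on the slab $T_1\le T\le T_0$, one has $y\ge y_1$ and $U\le U_0/8$ whenever $Y\ge Y_1$. Multiply $\Ga-\mathring\G$, the source $F$ and the Cauchy data of $w$ at $T_1$ by a cut-off function of $Y$ which vanishes for $Y\le Y_1$ and equals $1$ for $Y\ge Y_1+1$. By \eqref{SmallError}, the modified problem has the universal constants of Step 4. Estimate \eqref{Energy} then gives \eqref{Smallw} on the whole slab, so its solution reaches $T_0$.

In the region $Y\ge Y_1+1+2(T-T_1)$ the modification has no effect, by finite speed of propagation. There the new solution continues the old one smoothly, and $\Upsilon=0$ because it vanishes near $T=T_1$. This proves (ii). Bounds of higher order and weighted bounds on the slab follow from \eqref{Energy}.
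\end{proof}

\section{From the cylinder to the conformal boundary}
\label{Sec:Far}

\subsection{The gauge}

Conformal Gaussian systems are defined by $\hat\Gamma_{\bm0}{}^{\bm a}{}_{\bm b}=0$ and $\hat L_{\bm0\bm b}=0$, and their use requires a proof that the background congruence has no caustics. We avoid this by taking the values of these components from the background:
\begin{equation}
e_{\bm0}=\partial_\tau,\qquad\hat\Gamma_{\bm0}{}^{\bm a}{}_{\bm b}=\mathring\Gamma_{\bm0}{}^{\bm a}{}_{\bm b},\qquad\hat L_{\bm0\bm b}=\mathring L_{\bm0\bm b}.
\label{Gauge}
\end{equation}
The right-hand sides are regarded as given functions of the coordinates.

\begin{lemma}
\label{Lem:Gauge}
Let $\tg$ be vacuum near a spacelike hypersurface identified with an open subset of $\mathcal S_\star$. On it, prescribe a $\Theta^2\tg$-orthonormal frame with $e_{\bm0}$ future directed, and put $\beta_{\bm a}=\mathring d_{\bm a}/\Theta$. Then \eqref{Gauge} determines coordinates, a frame and a covector $\beta$ near the hypersurface. Wherever these are defined and $\tau<z_\star$, the frame is orthonormal for $\Theta^2\tg$ and $d_{\bm a}=\mathring d_{\bm a}$, where $\Theta$ and $\mathring d_{\bm a}$ are the background functions of the coordinates.
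\end{lemma}

\begin{proof}
By \eqref{Schouten}, the conditions \eqref{Gauge} are a system of ordinary differential equations for a curve with tangent $e_{\bm0}$, the frame and $\beta$. The spatial coordinates are kept constant along these curves. Since $\mathring\Gamma_{\bm0}$ takes values in $\mathfrak{so}(1,3)$, one has $\tg(e_{\bm a},e_{\bm b})=\Omega^{-2}g_{\bm{ab}}$ for some function $\Omega$, and
\[
\partial_\tau\Omega=\Omega\beta_{\bm0},\qquad
\partial_\tau\beta_{\bm b}=\mathring\Gamma_{\bm0}{}^{\bm c}{}_{\bm b}\beta_{\bm c}+\tfrac16\lambda\Omega^{-2}g_{\bm0\bm b}-\mathring L_{\bm0\bm b}-\tfrac12S_{\bm0\bm b}{}^{\bm{cd}}\beta_{\bm c}\beta_{\bm d}.
\]
This closed system does not involve $\tg$. The pair $(\Theta,\mathring d_{\bm b}/\Theta)$ solves it with the same initial values.
\end{proof}

\subsection{The evolution equations}

Let $\phi$ denote the independent components of $d_{\bm{abcd}}$, and let $\mathbf u\equiv(e_{\bm i},\hat\Gamma_{\bm i}{}^{\bm a}{}_{\bm b},\hat L_{\bm{ib}},\phi)$. In the gauge \eqref{Gauge}, the $(\bm0,\bm i)$ components of the first three equations in \eqref{XCFE} are
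\begin{subequations}
\label{Evolution}
\begin{align}
\partial_\tau e_{\bm i}{}^\alpha&=(\mathring\Gamma_{\bm0}{}^{\bm c}{}_{\bm i}-\hat\Gamma_{\bm i}{}^{\bm c}{}_{\bm0})e_{\bm c}{}^\alpha,\\
\partial_\tau\hat\Gamma_{\bm i}{}^{\bm a}{}_{\bm b}&=e_{\bm i}(\mathring\Gamma_{\bm0}{}^{\bm a}{}_{\bm b})+\hat\Gamma*\hat\Gamma+2S_{\bm b[\bm0}{}^{\bm{ac}}\hat L_{\bm i]\bm c}+\Theta d^{\bm a}{}_{\bm{b0i}},\\
\partial_\tau\hat L_{\bm{ib}}&=e_{\bm i}(\mathring L_{\bm0\bm b})+\hat\Gamma*\hat L+\mathring d_{\bm a}d^{\bm a}{}_{\bm{b0i}},
\intertext{where $*$ denotes contractions with constant coefficients. In any orthonormal frame with $e_{\bm0}=\partial_\tau$, the last equation in \eqref{XCFE} implies a system}
\big(\mathbf I+\mathbf A^0(e)\big)\partial_\tau\phi&+\sum_{\alpha=1}^3\mathbf A^\alpha(e)\partial_\alpha\phi=\mathbf B(\hat\Gamma)\phi,
\end{align}
\end{subequations}
with symmetric matrices $\mathbf A^\alpha(e)$ linear in the coefficients $e_{\bm i}{}^\alpha$; see \cite{Fri96} and \cite[Chapter 13]{Val16}. For the background $e_{\bm i}{}^0=0$. Thus \eqref{Evolution} is symmetric hyperbolic near the background solution $\mathring{\mathbf u}$. Its coefficients are smooth on $[0,z_\star]\times\mathcal S_\star$ and independent of $t$.

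\begin{proposition}
\label{Prop:Far}
Let $k\ge1$. Let $(\tilde h,\tilde K)$ be smooth vacuum Cauchy data on $\mathcal S_\star$ with bounded derivatives of every order, which differ from the background data by at most $\eps$ in the norm $\|\cdot\|_{k+5}$. If $\eps$ is below a universal constant, these data are induced by a vacuum metric $\tg$ on $\{r\ge r_\star\}$ such that $g=\Theta^2\tg$ extends smoothly to $\scri$, all $\|g\|_j$ are finite, and $\|g-\mathring g\|_k\le C\eps$.

If all the $\mu$-weighted norms of the perturbation of the data are finite, so are those of $g-\mathring g$. If the data are given only for $t\ge t_1$, the conclusions hold for $t\ge t_1+C$.
\end{proposition}

\begin{proof}
On $\mathcal S_\star$ let $e_{\bm0}$ be $\Theta^{-1}$ times the future unit normal. Obtain $e_{\bm i}$ by orthonormalising $\mathring e_{\bm i}$ with respect to $\Theta^2\tilde h$, and put $\beta_{\bm a}=\mathring d_{\bm a}/\Theta$. The definition of $\hat\Gamma$, equation \eqref{Schouten} and the Gauss-Codazzi equations express the initial value $\mathbf u_\star$ as a smooth function of the 2-jet of the data. Hence $\|\mathbf u_\star-\mathring{\mathbf u}_\star\|_{k+3}\le C\eps$. For data on a half-cylinder, cut this difference off in $t_1\le t\le t_1+1$.

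Apply Lemma \ref{Lem:Energy} to $\mathbf u-\mathring{\mathbf u}$, with $F=0$ and a $t$-invariant family of charts. The interval $[0,z_\star]$ is fixed, so for small $\eps$ the solution exists on all of it and obeys the stated bounds. Let $g$ be the metric for which $\{e_{\bm a}\}$ is orthonormal, and let $\tg\equiv\Theta^{-2}g$.

It remains to show that $\tg$ is vacuum. Let $c_0$ exceed the speed of propagation in $t$ of both $g$ and \eqref{Evolution}. Consider a compact region
\[
\mathcal Z=\{0\le\tau\le\tau_2,\ |t-t_0|\le R+c_0(\tau_2-\tau)\},\qquad\tau_2<z_\star,
\]
whose base lies where the data have not been cut off. Consider the set of $\tau_1\le\tau_2$ such that, on $\mathcal Z\cap\{\tau\le\tau_1\}$, the metric $\tg$ is vacuum and $\mathbf u$ consists of its conformal fields in the gauge \eqref{Gauge}. This set is closed.

At $\tau_1=0$, and at any $\tau_1<\tau_2$ in the set, the data induced on $\mathcal Z\cap\{\tau=\tau_1\}$ satisfy the constraints. Local existence for the Cauchy problem \cite{Cho52} continues the vacuum metric a little further, and the curves of Lemma \ref{Lem:Gauge} continue into this extension. By that lemma, the resulting fields solve \eqref{Evolution}. By uniqueness they equal $\mathbf u$ in $\mathcal Z$. So the set is all of $[0,\tau_2]$. The regions $\mathcal Z$ cover the domain in the statement.
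\end{proof}

\begin{remark}
Proposition \ref{Prop:Far} already extends the theorem of \cite{MinVal23} to $t_\bullet=\infty$ and to rotating backgrounds, with no decay required along the cylinder.
\end{remark}

\section{The construction of non-linear perturbations}
\label{Sec:Main}

\subsection{Existence and stability}

\begin{theorem}
\label{Thm:Main}
Fix a Kerr-de Sitter spacetime with $r_c$ positive and simple, and an integer $k\ge2$. There are $n\in\mathbb N$, $\eps_0>0$ and $C$, depending only on $k$, $m$ and $a$, such that the following holds for every admissible data set $\D$ and every $0<\eps\le\eps_0$.
\begin{itemize}
\item[(i)] Let $\D$ be two-sided with $\|\D-\mathring\D\|_n\le\eps$. Then there is a smooth vacuum metric $\tg$ on $\M$ which is a future development of $\D$ and is future causally geodesically complete. The metric $g=\Theta^2\tg$ extends smoothly to $\overline\M$, with $\scri$ spacelike. All $\|g\|_j$ are finite, and
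\[
\|g-\mathring g\|_k\le C\eps.
\]
\item[(ii)] Let $\D$ be one-sided with $[\D-\mathring\D]_n\le\eps$. Then, for some $y_0$, the data have a future development which contains $\M\cap\{y\ge y_0\}$. The metric $g=\Theta^2\tg$ extends smoothly to $\overline\M\cap\{y\ge y_0\}$, with $\scri$ spacelike. There all $\|g\|_j$ are finite, and
\[
[g-\mathring g]_k\le C\eps.
\]
Every causal geodesic which starts at sufficiently large $y$ is future complete.
\item[(iii)] In either case, if $\mu$ is a weight and $\|\D-\mathring\D\|_{j,\mu}<\infty$ for all $j$, then $g$ can be chosen so that also $\|g-\mathring g\|_{j,\mu}<\infty$ for all $j$.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{Existence.} Apply Proposition \ref{Prop:Near} with $k+10$ in place of $k$. The resulting metric $\tg_1$ induces data on $\mathcal S_\star$ which satisfy the hypotheses of Proposition \ref{Prop:Far}. In case (ii) this holds on a half-cylinder, and the rest of the argument is restricted to large $y$. We obtain a second metric $\tg_2$ on $\{r\ge r_\star\}$.

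To join the two, apply Lemma \ref{Lem:Gauge} to $\tg_1$, with the initial frame used in Proposition \ref{Prop:Far}. Its curves define a map $\Psi$ from the collar $\{r_\star\le r\le r_\star'\}$ into $Q_{\delta_0}$. This map is the identity on $\mathcal S_\star$, and it is the identity everywhere when $\tg_1=\bg$. It comes from ordinary differential equations on a fixed interval, whose coefficients involve first derivatives of $\tg_1$. So $\Psi-\mathrm{id}$ obeys the same small and weighted bounds as $\tg_1-\bg$, with a loss of at most two derivatives. Uniqueness for \eqref{Evolution} gives $\Psi^*\tg_1=\tg_2$.

With a cut-off function of $r$, interpolate between the identity near $r_\star$ and $\Psi$ near $r'_\star$. The resulting map $\Psi'$ is uniformly $C^1$-close to the identity, hence a diffeomorphism onto its image. The metric equal to $\tg_1$ for $r\le r_\star$, to $\Psi'^*\tg_1$ on the collar and to $\tg_2$ for $r\ge r'_\star$ is smooth and vacuum. It satisfies all the stated bounds, including those in (iii). The level sets of $\tau$, among them $\scri$, are spacelike because $g$ is close to $\mathring g$.

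\smallskip
\emph{Causal structure.} For $r\ge r_\star$, the function $\tau$ is a time function and $t$ changes by a bounded amount along any causal curve. Together with Step 2 of Proposition \ref{Prop:Near}, this shows that in case (i) every past inextendible causal curve ends on $\C$. It also shows that every future inextendible causal curve through an interior point satisfies $\Theta\to0$.

In case (ii), $Y$ changes by at most $2(T_0-T_1)$ across the slab of Step 5 of that proposition, and \eqref{Causal} applies below the slab. Hence, for large $y_0$, the causal past of $\{y\ge y_0\}$ lies in the region where the metric has been shown to be vacuum, and it is a future development. For the same reason, future directed causal curves from sufficiently large $y$ remain in $\{y\ge y_0\}$.

\smallskip
\emph{Completeness.} The generators of $\C_+$, and in case (i) those of $\C_-$, are complete because $V$ and $U$ are affine. Any other future inextendible causal geodesic $x$ under consideration enters the interior, so $s\equiv-\log\Theta\to\infty$ along it. Normalise it by $\tg(\dot x,\dot x)\in\{0,-1\}$. The transformation law of the connection gives
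\[
\ddot s=-\dot s^2+g^{-1}(\dd\Theta,\dd\Theta)\,\tg(\dot x,\dot x)-\Theta^{-1}(\nabla^2\Theta)(\dot x,\dot x),
\]
where $\nabla$ is the connection of $g$. Near $\scri$ the covector $\dd\Theta$ is uniformly timelike, so the components of $\dot x$ are bounded by $C|\dot\Theta|=C\Theta\dot s$. The last term is therefore $O(\Theta\dot s^2)$, and $\ddot s\le C-\frac12\dot s^2$ for small $\Theta$. Thus $\dot s$ is bounded above, and $s\to\infty$ requires an infinite affine parameter.
\end{proof}

\begin{corollary}
\label{Cor:Convergence}
Let $\D$ be any admissible one-sided data set such that $(\gamma,\zeta)\to(\mathring\gamma,\mathring\zeta)$ uniformly on $\Sph$ as $V\to\infty$. Then the conclusions of Theorem \ref{Thm:Main}(ii) hold, and $|g-\mathring g|_j\to0$ as $y\to+\infty$ for every $j$, uniformly from the horizon to $\scri$.
\end{corollary}

\begin{proof}
By interpolation, $[\D-\mathring\D]_j=0$ for all $j$. Choose numbers $v_j\ge0$, $j\ge1$, with $v_{j+1}\ge v_j+2$ and $|\D-\mathring\D|_j\le2^{-j}$ for $y\ge v_j$. Let $\log\mu$ be piecewise linear, with $\mu=1$ for $y\le v_1$ and $\mu(v_j)=j$. Then $\mu$ is a weight which tends to infinity, and (H3) holds. Apply parts (ii) and (iii) of the theorem.
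\end{proof}

\begin{remark}
The weights in (iii) include $e^{\nu|y|}$ for $\nu<1$ and, up to equivalence, all powers of $1+|y|$. The identification of the development with $\M$ may depend on $k$ and $\mu$.
\end{remark}

\begin{remark}
The field $\phi$ is bounded. So the Weyl tensor of $\tg$, measured in the orthonormal frame $\{\Theta e_{\bm a}\}$, is $O(r^{-3})$ uniformly in $t$. In this sense the cosmic no-hair property holds uniformly up to the asymptotic points.
\end{remark}

\subsection{Horizons which never settle down}
\label{Sec:Examples}

We finish by constructing data which satisfy (H1) and do not converge. Let $A$ be any smooth trace-free field of $\mathring\gamma$-symmetric endomorphisms of $T\Sph$. Let $p(v)$ be any smooth function which is bounded with all its derivatives and satisfies $p(0)=0$ and $p'\in L^2(0,\infty)$. On $\C_+$ put
\[
\gamma=\Phi^2\,\mathring\gamma\big(e^{\epsilon p(v)A}\cdot,\cdot\big).
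\]
The first constraint in \eqref{Constraints} becomes $\Phi''-\Phi'=-q\Phi$, where $q\equiv\frac18\epsilon^2p'^2\tr A^2$ and a prime denotes $\partial_v$. It is implied by
\[
\Phi'(v)=\int_v^\infty e^{v-v'}q(v')\Phi(v')\,\dd v',\qquad\Phi(0)=1.
\]
Since $\int q\,\dd v=O(\epsilon^2)$, this equation has a bounded solution for small $\epsilon$, by contraction. Differentiating it shows that $\Phi-1$ is $O(\epsilon^2)$ with all its derivatives. It also shows that $\Phi'$ and its angular derivatives are $O(\epsilon^2)$ in $L^1(\dd v)$.

The second constraint, with $\zeta=\mathring\zeta$ on $\mathcal B$, becomes
\[
\partial_v(\Phi^2\zeta)=\epsilon p'\,W-\Phi^2\,\dd(\Phi'/\Phi),\qquad W\equiv\tfrac12\Phi^2\dv_\gamma A.
\]
Here $W$ is a smooth function of $(p,\Phi,\dd\Phi,\theta)$. Let $\widehat W$ be its primitive in $p$. Then $p'W=\partial_v\widehat W$ up to terms linear in $\Phi'$ and $\dd\Phi'$, which are integrable. Hence $\zeta-\mathring\zeta$ is $O(\epsilon)$ with all its derivatives, uniformly in $v$.

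Make an independent choice of $(p,A)$ on $\C_-$. The resulting data set is admissible and satisfies $\|\D-\mathring\D\|_n=O(\epsilon)$, so Theorem \ref{Thm:Main}(i) applies for small $\epsilon$. The Gauss curvature of the sections is
\[
\mathcal K=\mathring{\mathcal K}+\tfrac12\epsilon\,p(v)\,\dv\dv A+O(\epsilon^2).
\]
Take $p(v)=\sin\log(1+v)$, and a generator on which $\dv\dv A\neq0$. For small $\epsilon$ the curvature $\mathcal K$ has no limit along this generator. This horizon approaches no stationary horizon, and its development still has a smooth conformal boundary.

\section{Conclusions}
\label{Sec:Conclusions}

The Cosmological region of the Kerr-de Sitter spacetime is stable under uniformly small perturbations of its horizons. Near an asymptotic point, only the late-time geometry of one horizon matters for the existence of a smooth conformal boundary. In particular, by Corollary \ref{Cor:Convergence}, any argument showing that a Cosmological horizon settles down to Kerr-de Sitter with bounded derivatives, from small or large data and at any rate, also yields a half-cylinder of $\scri$.

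Three limitations should be noted. The argument loses derivatives, and we have not tried to find the least value of $n$. The estimates are uniform along the cylinder $\scri$, but they do not give a regular conformal structure at the asymptotic points themselves, which the background also lacks. Finally, the damping in \eqref{Damped} comes from the surface gravity, so the case of a degenerate Cosmological horizon is not covered.

\end{document}
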